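# Near-Optimal Edge Coloring of Multigraphs in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

By the Goldberg–Seymour theorem and its algorithmic proofs, a multigraph with maximum degree $\Delta$ and chromatic index $\chi'$ can be edge colored with $\max\{\chi',\Delta+1\}$ colors in polynomial time. The polynomial is large. The near-linear time algorithms known for multigraphs guarantee only the bounds of Vizing and Shannon, which can exceed $\chi'$ by a factor close to $3/2$.

Our main result is a randomized algorithm that colors every $m$-edge multigraph with
$$\max\{\chi',\ \Delta+O(\Delta^{1-c})\}$$
colors in $\widetilde O(m)$ expected time, for an absolute constant $c>0$. The coloring is always asymptotically optimal, and it is exactly optimal once $\chi'$ exceeds $\Delta$ by this lower-order term.

We also show how to use only $\max\{\chi',\Delta+2\}$ colors in $m^{1+o(1)}\,\mathrm{poly}(\Delta)$ expected time, given the recent almost-linear time algorithm for maximum matching.

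The main algorithm handles edges of high multiplicity with a few matchings, called *templates*, each standing for a large block of colors. It then shuffles the templates along alternating paths until the remaining edges fit into the space left free.

## 1 Introduction

Let $G=(V,E)$ be a loopless multigraph with $n$ vertices, $m$ edges, maximum degree $\Delta$ and maximum multiplicity $\mu$. A **$q$ edge coloring** partitions $E$ into $q$ matchings. The least possible $q$ is the chromatic index $\chi'$. A matching has at most $(|S|-1)/2$ edges inside a set $S$ of odd size. Hence $\chi'\ge\max\{\Delta,\Gamma\}$, where
$$\Gamma(G):=\max_{|S|\ge3\text{ odd}}\ \frac{2e(S)}{|S|-1}$$
is the **density** of $G$, and $e(S)$ counts the edges inside $S$.

**Simple graphs.** Here $\Delta+1$ colors suffice [Viz64], and deciding whether $\Delta$ suffice is NP-hard [Hol81]. Assadi [Ass25] obtained $\Delta+O(\log n)$ colors in near-linear time. Assadi, Behnezhad, Bhattacharya, Costa, Solomon and Zhang then reached $\Delta+1$ colors in randomized near-linear time [ABB+25], and in deterministic almost-linear time [ABB+26].

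**Multigraphs.** With parallel edges, $\chi'$ can be as large as $3\Delta/2$. Goldberg [Gol73] and Seymour [Sey79] conjectured that $\chi'\le\max\{\lceil\Gamma\rceil,\Delta+1\}$, and Chen, Jing and Zang [CJZ19] proved it. Polynomial time algorithms followed [Jin23, CHYZ24], the latter with runtime $O(n^5m^3)$.

Earlier algorithms use $1.1\chi'+0.8$ colors in $O(m(n+\Delta))$ time [NK90], or $\chi'+O(\sqrt{\chi'})$ colors in polynomial time [SS08]. Asymptotic and logarithmic bounds appear in [Kah96, IS20, Pla13, HK15].

In near-linear time, the best guarantees we know of are Vizing's $\Delta+\mu$ and Shannon's $\lfloor3\Delta/2\rfloor$, both achieved in [ABB+25]. Neither adapts to the density. On a long odd cycle with multiplicities $\Delta/2$, both equal $3\Delta/2$, while $\chi'$ is close to $\Delta$.

> **Open Question 1.** How close to the Goldberg–Seymour bound can one get in near-linear time?

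**Small degrees.** For simple graphs, an $\widetilde O(m\Delta)$ time algorithm has been known since [GNKLT85]. We know of no counterpart for multigraphs, even with a few extra colors.

> **Open Question 2.** Can one use $\chi'+O(1)$ colors in time almost linear in $m$ and polynomial in $\Delta$?

### 1.1 Our Contributions

Our main result matches the Goldberg–Seymour bound up to a lower-order term added to $\Delta$. Nothing is added to the density.

> **Result 1 (Main Result; formalized in Theorem 3).** For an absolute constant $c>0$, every multigraph can be edge colored with $\max\{\lceil\Gamma\rceil,\ \Delta+O(\Delta^{1-c})\}$ colors in $\widetilde O(m)$ expected time.

In particular, for every $\varepsilon>0$ the algorithm uses at most $(1+\varepsilon)\chi'+O_\varepsilon(1)$ colors. On every multigraph with $\chi'\ge(1+\varepsilon)\Delta$ and $\Delta$ large in terms of $\varepsilon$, it finds an *optimal* coloring.

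> **Result 2 (formalized in Theorem 4).** Every multigraph can be edge colored with $\max\{\lceil\Gamma\rceil,\ \Delta+2\}$ colors in $m^{1+o(1)}\,\mathrm{poly}(\Delta)$ expected time.

This is almost-linear time for $\Delta=m^{o(1)}$, and the coloring is optimal whenever $\chi'\ge\Delta+2$. Result 2 is a reduction to perfect matching, and the stated time uses the recent preprint [OAI26]. Result 1 does not depend on that preprint.

Neither result reaches the exact bound $\max\{\lceil\Gamma\rceil,\Delta+1\}$, and attaining it in near-linear time remains open. Our constant $c$ is small and we have not optimized it.

### 1.2 Our Techniques

**Earlier approaches.** The algorithm of [Ass25] peels off one matching per color, found by random walks. A walk gets stuck in an odd cycle with probability about $1/\Delta$ per step. With parallel edges, this probability can be a constant.

Alternatively, one can decompose the multigraph approximately into matchings, using Edmonds' theorem and multiplicative weights [PST95]. But reaching precision $\varepsilon$ this way costs a $\mathrm{poly}(1/\varepsilon)$ overhead and a pass over the graph for every matching.

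#### Our Approach

Call a pair of vertices *heavy* if its multiplicity is at least $\mathrm{poly}(\varepsilon)\Delta$, and *light* otherwise. Heavy pairs are few, so we can afford the expensive method on them even for $\varepsilon=\Delta^{-\Omega(1)}$. This yields $\mathrm{poly}(1/\varepsilon)$ templates, each with its own block of colors. Light pairs have so small a multiplicity that the bound $\Delta+\mu$ is good enough for them.

The difficulty is in combining the two. A light edge can use a block only if the template leaves *both* of its ends free, and there may be no such block. We fix this by swapping random alternating paths between templates, pairing the templates along the dimensions of a hypercube. The paths may be long, but each changes the free blocks of only two vertices. As a result, each vertex ends up noticeably correlated with only $\mathrm{poly}(1/\varepsilon)$ others, and its light edges to these are negligible.

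For exact optimality, we split the multigraph along dense odd sets. This operation is classical [Sey79, Pla13], and we show how to perform all the splits quickly. When the density threshold is well above $\Delta$, the pieces have few vertices, so a slow exact algorithm can color them.

For Result 2 we follow Plantholt's scheme [Pla13] of alternately removing a matching and splitting, which loses logarithmically many colors. We instead color small pieces exactly. In a large piece, deleting $O(\Delta^2)$ well-spread edges shrinks every dense set. All the deleted edges can be kept disjoint, so together they cost one color.

## 2 Preliminaries

**Notation.** The input is a list of $m$ edges. Isolated vertices are always discarded, and $\widetilde O$ hides $\mathrm{polylog}(m)$ factors. We write $\mu_{uv}$ for the multiplicity of the pair $uv$, $e(S,T)$ for the number of edges between disjoint sets $S$ and $T$, and $\delta(S):=e(S,V\setminus S)$. A set is odd or even according to its size. We set $\Gamma=0$ if $n<3$.

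### 2.1 Probabilistic Tools

Besides the Chernoff and Hoeffding bounds, we use the following.

**Proposition 2.1** (cf. [OD14, Chapter 9]). *If $Z$ is a polynomial of degree at most two in independent uniform signs, with variance at most $\sigma^2$, then $\Pr(|Z-\mathbb EZ|>\lambda\sigma)\le e^{-\lambda/e}$ for all $\lambda\ge2e$.*

**Proposition 2.2** ([MT10]). *Consider bad events determined by independent variables. Suppose each has probability at most $p$ and shares variables with at most $D$ others, where $ep(D+1)\le1$. Repeatedly resampling the variables of an occurring event leads to an outcome that avoids all of them. The expected number of resamplings is at most the number of events.*

### 2.2 Basic Facts about Matchings, Cuts and Colorings

**Proposition 2.3** ([Edm65, PR82, GLS88]). *Let $r$ be a positive integer. The vector $(\mu_{uv}/r)$ is a convex combination of matchings if and only if $\max\{\Delta,\Gamma\}\le r$. In $\mathrm{poly}(n,\log r)$ time, one can test this condition and find such a combination with at most $n^2$ matchings.*

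**Proposition 2.4** ([DP14]). *A $(1-\varepsilon)$-approximate maximum weight matching can be found in $O(m\varepsilon^{-1}\log\varepsilon^{-1})$ time.*

**Proposition 2.5** (partial Gomory–Hu trees; [HKP07]). *Given a multigraph and an integer $k$, one can find in $m\cdot\mathrm{poly}(k,\log m)$ expected time a tree whose nodes partition the vertices, such that:*

1. *no cut with fewer than $k$ edges separates two vertices of one node;*
2. *the cut defined by each tree edge is a minimum cut separating its two end nodes.*

**Proposition 2.6** ([ABB+25]). *A $(\Delta+\mu)$ edge coloring can be found in $\widetilde O(m)$ expected time.*

**Proposition 2.7** ([Jin23, CHYZ24]). *A $\max\{\lceil\Gamma\rceil,\Delta+1\}$ edge coloring can be found in $\mathrm{poly}(m)$ time.*

## 3 A Fast Algorithm for Splitting Along Dense Sets

This section develops a subroutine used in both results.

**Definition 3.1.** Let $S_1,\dots,S_p$ be disjoint vertex sets. The **outer graph** $G_0$ is obtained by contracting each $S_i$ to a vertex. The **piece** $P_i$ is obtained by contracting $V\setminus S_i$ to a vertex $z_i$. Loops are removed in both.

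An odd set $S$ is **$k$-solid** if $2e(S)>k(|S|-1)$, and every even $U\subset S$ satisfies
$$2e(U)+2e(U,S\setminus U)\ge k|U|. \tag{1}$$

**Theorem 1.** *Given $G$ and an integer $k\ge\Delta$, one can find disjoint $k$-solid sets, each inducing a connected subgraph, whose outer graph has $\Gamma(G_0)\le k$. The expected time is $m\cdot\mathrm{poly}(k,\log m)$.*

### 3.1 Properties of the Pieces

**Observation 3.2.** *Given $q$ edge colorings of $G_0,P_1,\dots,P_p$, one can find a $q$ edge coloring of $G$ in $O(m+pq)$ time.*

*Proof.* The edges leaving $S_i$ share a vertex in $G_0$ and also in $P_i$, so they have distinct colors in each. Permute the colors of $P_i$ to agree with $G_0$ on these edges. ∎

**Claim 3.3.** *Let $S$ be $k$-solid, where $k\ge d\ge\Delta(G)$, and let $P$ be its piece, with contracted vertex $z$. Then:*

1. *$\delta(S)<d-(k-d)(|S|-1)$;*
2. *every odd set $W\ni z$ of $P$ has $2e(W)\le d(|W|-1)$.*

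*In particular, contracting $S$ or its complement keeps all degrees at most $d$, and $\Gamma(P)\le\max\{\Gamma(G),d\}$.*

*Proof.* The first part follows from $\delta(S)\le d|S|-2e(S)$. For the second, let $U=W\setminus\{z\}$. By (1),
$$2e(W)=2\sum_{v\in U}\deg(v)-\big(2e(U)+2e(U,S\setminus U)\big)\le(2d-k)|U|\le d|U|.\qquad∎$$

### 3.2 The Greedy Family

We treat the components separately, so assume $G$ is connected. Define
$$f(S):=k|S|-2e(S)=\delta(S)+\sum_{v\in S}(k-\deg(v)).$$
This is the cut function of the multigraph $G^+$ in which every $v$ is joined to a new root by $k-\deg(v)$ edges. Note that $\Gamma\le k$ exactly when $f\ge k$ on all odd sets.

Call a set *live* if it is disjoint from the sets chosen so far. While some live odd set has $f<k$, choose a live odd set minimizing $f$. Let $S_1,\dots,S_p$ be the result.

**Lemma 3.4.** *These sets have the properties stated in Theorem 1.*

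*Proof.* The inequality $f(S_i)<k$ is the first condition of solidity, and $f(S_i)\le f(S_i\setminus U)$ is (1).

Suppose $G[S_i]$ is disconnected, and let $C$ be an odd component. Then $f(S_i)=f(C)+f(S_i\setminus C)$. The last term is positive because $G$ is connected, which contradicts the choice of $S_i$.

Let $f_i$ be the function $k|U|-2e(U)$ in the multigraph with $S_1,\dots,S_i$ contracted. We show by induction that $f_i(U)\ge k$ for every odd $U$ containing a contracted vertex. If $U$ avoids the vertex of $S_i$, then $f_i(U)=f_{i-1}(U)$. Otherwise, expand that vertex to get an odd set $U'$ with
$$f_i(U)=f_{i-1}(U')-f(S_i)+k.$$
Either $U'$ contains a contracted vertex, or it was live when $S_i$ was chosen. In both cases $f_{i-1}(U')\ge f(S_i)$, which completes the induction.

At the end, the odd sets with no contracted vertex have $f\ge k$ by the stopping rule. ∎

### 3.3 Implementation Details and Concluding the Proof of Theorem 1

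We choose many sets at once. Minimum odd cuts are read from a Gomory–Hu tree as in [PR82]; partial trees were used to find dense odd sets in [AG14].

> **Algorithm 1.** Repeat the following round.
> 1. Merge all chosen sets into the root of $G^+$. Compute the tree of Proposition 2.5, rooted at the node containing the root. For a tree edge $g$, let $W_g$ be the set of vertices below it.
> 2. Let $\lambda$ be the minimum of $f(W_g)$ over odd $W_g$. Stop if no $W_g$ is odd or $\lambda\ge k$.
> 3. Choose all inclusion-maximal sets among the odd $W_g$ with $f(W_g)=\lambda$.

Let $T$ be a live odd set with $f(T)<k$. It is a union of tree nodes. So it is the symmetric difference of the sets $W_g$ over the tree edges $g$ with exactly one end in $T$. By parity and Proposition 2.5,
$$\text{one such edge } g \text{ has } W_g \text{ odd and } f(W_g)\le f(T). \tag{2}$$
Hence the stopping rule is correct, and in every other round $\lambda$ is the minimum of $f$ over live odd sets. The sets chosen in one round are disjoint, so Algorithm 1 is an execution of the greedy rule.

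**Lemma 3.5.** *Each value of $\lambda$ occurs in $O(\log n)$ rounds.*

*Proof.* Call an inclusion-minimal live odd set with $f=\lambda$ a *core*. We first show that distinct cores $T,T'$ are disjoint. Suppose they intersect.

- If $T\cap T'$ is odd, then so is $T\cup T'$, and $f(T\cap T')+f(T\cup T')\le2\lambda$.
- Otherwise both differences are odd, and $f(T\setminus T')+f(T'\setminus T)\le2\lambda$.

These are the standard inequalities for cut functions. Either one gives a proper odd subset of $T$ with $f=\lambda$, a contradiction.

Every set chosen in a round contains a core, which then stops being live. Now take a core $T$ that stays live, and the edge $g$ from (2). The set $W_g$ lies in a chosen set $W$. The lower end of $g$ is in $W$, so its upper end is the one in $T$, and this end is outside $W$. Thus $W=W_g$, and $T$ contains the node just above $W$.

Since cores are disjoint, distinct surviving cores give distinct chosen sets. So at most half of the cores survive a round. No new core of value $\lambda$ appears, because the values of $f$ do not change. ∎

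The value $\lambda\in\{0,\dots,k-1\}$ never decreases, so there are $O(k\log n)$ rounds. As $G^+$ has at most $nk$ edges, Theorem 1 follows. ∎

## 4 A Near-Linear Time Algorithm for Approximate Coloring

**Theorem 2.** *There is an absolute constant $c_0>0$ with the following property. Given $G$ and an integer $r\ge\max\{\Delta,\Gamma\}$, one can color $G$ with $r+O(r^{1-c_0})$ colors in $\widetilde O(m)$ expected time.*

If $r\ge2\Delta$, or if $r$ is bounded by a constant, Proposition 2.6 suffices. So assume that $r<2\Delta$ and that $r$ is large. Let $1/\varepsilon$ be the largest power of two not exceeding $r^{c_0}$, and set
$$\theta:=\varepsilon^8,\qquad N=2^L:=\varepsilon^{-32},\qquad b:=r/N,\qquad x_{uv}:=\mu_{uv}/r.$$
Every $\mathrm{poly}(1/\varepsilon)$ below has a fixed degree. We take $c_0$ small enough that all of them are at most $\sqrt r$.

A pair $uv$ is **heavy** if $x_{uv}\ge\theta$, and **light** if $0<x_{uv}<\theta$. Let $h_v$ and $\ell_v$ be the sums of $x$ over the heavy and light pairs at $v$, so $h_v+\ell_v\le1$. The number $m'$ of heavy pairs is at most $m/(\theta r)$. Therefore
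$$m'\cdot\mathrm{poly}(1/\varepsilon,\log m)=\widetilde O(m). \tag{3}$$

> **Algorithm 2.**
> 1. Compute matchings $M_1,\dots,M_N$ of heavy pairs, the *templates* (Lemma 4.1).
> 2. Shuffle the templates (Lemma 4.3).
> 3. Assign most light edges to an index $i$ such that $M_i$ covers neither end (Lemma 4.4).
> 4. For each $i$, use a separate block of colors for the light edges assigned to $i$, together with $\lfloor b\rfloor$ edges of each pair in $M_i$.
> 5. Color the remaining edges with new colors.

### 4.1 Computing the Templates

Throughout, $n_e$ denotes the number of current matchings that contain the heavy pair $e$.

**Lemma 4.1.** *In $\widetilde O(m)$ expected time, one can find $N$ matchings of heavy pairs such that every heavy pair satisfies*
$$(1-O(\varepsilon))Nx_e\le n_e\le(1-\varepsilon)Nx_e.$$

*Proof.* We first build a possibly longer list of matchings, and then shorten it.

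*Building the list.* Let $N_0$ be the least power of two that is at least $N$ and at least $\varepsilon^{-10}\ln m$. Start with an empty list, and let $w_e:=(1-\varepsilon)^{\theta n_e/x_e}$. In each of $N_0$ iterations, append a $(1-\varepsilon)$-approximate maximum weight matching for the weights $w_e/x_e$, found by Proposition 2.4.

By Proposition 2.3, some matching has weight at least $\sum_ew_e$. Also $(1-\varepsilon)^y\le1-\varepsilon y$ for $y=\theta/x_e\le1$. So each iteration multiplies $\sum_ew_e$ by at most $1-\varepsilon(1-\varepsilon)\theta$. At the end,
$$(1-\varepsilon)^{\theta n_e/x_e}\le m\cdot\exp\big(-\varepsilon(1-\varepsilon)\theta N_0\big).$$
Since $\ln m\le\varepsilon^2\theta N_0$, this gives $n_e\ge(1-3\varepsilon)N_0x_e$.

*Shortening the list.* We repeatedly halve the length $K$ of the list until it equals $N$. The halving step is a form of swap rounding [CVZ11].

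Pair up the matchings. The union of two paired matchings consists of paths and even cycles, where a common edge counts as a cycle of length two. Let $s=\lceil K^{1/4}\rceil$. Divide each component with at least $s$ edges into stretches of $s$ to $2s$ consecutive edges, and delete a uniformly random edge from each stretch. In each resulting component, a fair coin decides which of the two matchings to keep. What remains is one matching.

Each copy of $e$ is kept with probability at least $(1-1/s)/2$, and different pairs of matchings are independent. As long as $n_e\ge K\theta/2$, we have $n_e\ge K^{3/4}/2$. By the Chernoff bound, the new count is then below $(1-2/s)n_e/2$ with probability $\exp(-\Omega(K^{1/4}))$.

Attach to each stretch the coin of the component that follows its deleted edge. Initial segments of paths, and components with fewer than $s$ edges, have their own coins. The fate of a copy now depends on at most three variables, and each variable affects $O(s)$ copies. So each bad event shares variables with $O(Ks)$ others, and Proposition 2.2 avoids all of them.

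Over all halvings, the ratio $n_e/K$ drops by a relative amount of at most $\sum_K2K^{-1/4}=O(\varepsilon^8)$. In particular, $n_e\ge K\theta/2$ holds throughout.

Finally, delete surplus copies to get the upper bound. The lower bound survives because $\varepsilon Nx_e\ge1$. The runtime follows from (3). ∎

Let $A_v$ be the set of indices $i$ such that $M_i$ does not cover $v$, and let $p_v:=|A_v|/N$. We store $A_v$ only for vertices in heavy pairs. The upper bound in Lemma 4.1 gives
$$p_v\ge1-(1-\varepsilon)h_v\ge\max\{\varepsilon,\ell_v\}. \tag{4}$$

**Remark 4.2.** Each random experiment in the rest of this section has $m\cdot\mathrm{poly}(r)$ bad events, each of probability $\exp(-r^{\Omega(1)})$. Every event depends on $\mathrm{poly}(r)$ variables and can be checked in $\mathrm{poly}(r)$ time, and every variable affects $\mathrm{poly}(r)$ events.

We avoid these events in one of two ways. Let $C$ be a large constant.

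- If $r\ge\log^Cm$, we sample once *without checking*. This succeeds with high probability by a union bound.
- Otherwise we apply Proposition 2.2, in $m\cdot\mathrm{poly}(r)=\widetilde O(m)$ expected time.

### 4.2 Shuffling the Templates

So far $A_u\cap A_v$ could be empty for every light pair $uv$. The next lemma is the key step. It makes the sets $A_v$ behave like independent random sets in the two respects we need.

**Lemma 4.3.** *In $\widetilde O(m)$ expected time, one can modify the templates, keeping every $n_e$ and $p_v$ unchanged, so that the following holds with high probability.*

1. *For every vertex $u$ and index $i$,*
$$\sum_{v:\ uv\text{ light},\ i\in A_v}\frac{x_{uv}}{p_v}\le\ell_u+\varepsilon^2.$$
2. *Every vertex lies in at most $\varepsilon^{-3}$ **exceptional** light pairs, and all other light pairs satisfy*
$$|A_u\cap A_v|\ge(1-2\varepsilon)Np_up_v.$$

*Proof.* Identify the indices with $\{0,1\}^L$. For $j=1,\dots,L$, perform the following round. Pair up the templates whose indices differ only in bit $j$. For every path component of the union of two paired templates, toss a fair coin to decide whether to swap the two templates along it. This preserves all $n_e$ and $p_v$.

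A *cell* of depth $j$ is the set of indices with a given prefix of length $j$. Let $B$ be a cell of depth $j-1$, with halves $B_0$ and $B_1$. Rounds $j,\dots,L$ do not change $|A_v\cap B|$. After round $j$, define
$$D_v(B):=|A_v\cap B_0|-|A_v\cap B_1|.$$

Condition on the earlier rounds. A vertex is free in exactly one of two paired templates precisely when it is an end of a path in their union. Hence $D_v(B)$ is a sum of at most $|B|/2$ independent uniform signs, one for each such path ending at $v$. Each coin appears in these sums for just two vertices, and different cells use different coins.

*Proof of Part 1.* For each cell $B$, define
$$Y_u(B):=\sum_{v:\ uv\text{ light}}\frac{x_{uv}}{p_v}\cdot\frac{|A_v\cap B|}{|B|}.$$
The cell of depth $0$ has $Y_u=\ell_u$, and we must bound $Y_u$ on single indices. For a cell $B$ of depth $j-1$, after round $j$,
$$Y_u(B_0)-Y_u(B)=Y_u(B)-Y_u(B_1)=\sum_{v:\ uv\text{ light}}\frac{x_{uv}D_v(B)}{p_v|B|}.$$
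This is a linear form in the signs. By (4), each coefficient has absolute value at most $2\theta/(\varepsilon|B|)\le\varepsilon^7$, and the absolute values sum to at most $1/\varepsilon$. So the squares sum to at most $\varepsilon^6$.

By Hoeffding's bound, the form exceeds $\varepsilon^2/L$ in absolute value with probability at most $2\exp(-1/(2\varepsilon^2L^2))$. We declare this a bad event of round $j$. If none occurs, summing over the $L$ rounds proves Part 1.

*Proof of Part 2.* For a light pair $uv$, define
$$Q_{uv}^j:=\sum_{B\text{ of depth }j}\frac{|A_u\cap B|\cdot|A_v\cap B|}{|B|}.$$
Then $Q^0_{uv}=Np_up_v$ and $Q^L_{uv}=|A_u\cap A_v|$. Expanding the products gives
$$Z_{uv}^j:=Q_{uv}^j-Q_{uv}^{j-1}=\sum_{B\text{ of depth }j-1}\frac{D_u(B)D_v(B)}{|B|}.$$

The terms of this sum are independent. Since $\mathbb E[D_v(B)^4]\le3(|B|/2)^2$, the Cauchy–Schwarz inequality bounds the second moment of each term by $1$. So $\mathrm{Var}(Z^j_{uv})\le N$. By Proposition 2.1, the event
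$$|Z^j_{uv}-\mathbb EZ^j_{uv}|>N^{3/4}$$
has probability $\exp(-\Omega(N^{1/4}))$. We declare it a bad event of round $j$ as well.

It remains to bound the means. Only coins shared by $u$ and $v$ contribute to $\mathbb E[D_u(B)D_v(B)]$, and each contributes $\pm1$. In one round, $u$ is an end of at most $N/2$ paths, and each path has only one other end. Cells of depth $j-1$ have size $2^{L-j+1}$. Hence, whatever the outcomes of the rounds,
$$\sum_v\sum_{j=1}^L|\mathbb EZ^j_{uv}|\le\sum_{j=1}^L\frac{N/2}{2^{L-j+1}}<N.$$

Call $uv$ exceptional if $\sum_j|\mathbb EZ^j_{uv}|>\varepsilon^3N$. There are at most $\varepsilon^{-3}$ such pairs at $u$. If no bad event occurs, every other light pair has
$$|A_u\cap A_v|\ge Np_up_v-\varepsilon^3N-LN^{3/4}\ge(1-2\varepsilon)Np_up_v,$$
where we used $N^{3/4}=\varepsilon^8N$ and $p_up_v\ge\varepsilon^2$.

A coin affects only events at the ends of its path and at their light neighbors, so Remark 4.2 applies to each round. The swaps themselves take $O(m'NL)$ time, which is covered by (3). ∎

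### 4.3 Assigning the Light Edges

**Lemma 4.4.** *Suppose the conclusions of Lemma 4.3 hold. In $\widetilde O(m)$ expected time, one can assign some of the light edges $uv$ to indices in $A_u\cap A_v$ so that, with high probability:*

1. *the edges assigned to any one index have maximum degree at most $(1+6\varepsilon)b$ and multiplicity at most $2\varepsilon b$;*
2. *every vertex has at most $4\varepsilon r$ unassigned light edges.*

*Proof.* Treat each light edge $uv$ independently, naming its ends so that $p_u\le p_v$. Draw up to $\lceil\ln(1/\varepsilon)/p_v\rceil$ uniform elements of $A_u$. Assign the edge to the first one that lies in $A_v$, if there is one.

*One edge.* There are at most $\varepsilon^{-2}$ draws, from a set of size at least $\varepsilon N$. So any light edge receives a given index with probability at most $\varepsilon^{-3}/N$.

If the pair is not exceptional, each draw succeeds with probability at least $(1-2\varepsilon)p_v$. The edge then stays unassigned with probability at most $\varepsilon^{1-2\varepsilon}\le2\varepsilon$. By symmetry, it receives each index of $A_u\cap A_v$ with probability at most
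$$\frac1{|A_u\cap A_v|}\le\frac{1+3\varepsilon}{Np_up_v}.$$

*One vertex.* At most $\varepsilon^{-3}\theta r=\varepsilon^5r$ edges at a vertex $u$ belong to exceptional pairs. By Lemma 4.3 and (4), the expected number of edges at $u$ assigned to $i$ is at most
$$(1+3\varepsilon)\,b\cdot\frac{\ell_u+\varepsilon^2}{p_u}+\varepsilon^2b\le(1+5\varepsilon)b.$$
The expected number of edges of one pair assigned to $i$ is at most $\varepsilon^5b$. The expected number of unassigned light edges at $u$ is at most $3\varepsilon r$.

Each of these counts is a sum of independent indicators. By the Chernoff bound, it exceeds its claimed limit with probability $\exp(-\Omega(\varepsilon^2b))$. So Remark 4.2 applies.

*Runtime.* The number of draws is $O(\log r)$ times the sum of $1/\max\{p_u,p_v\}$ over the light edges. Edges for which this maximum is at least $1/2$ contribute at most $2m$. A vertex with $p_v<1/2$ has degree at least $r/2$ by (4), and its light edges contribute at most $\ell_vr/p_v\le r\le2\deg(v)$. The sum is therefore $O(m)$. ∎

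### 4.4 Concluding the Proof of Theorem 2

The two conclusions of Lemma 4.4 can be checked in $\widetilde O(m)$ time. If one fails, we restart.

Give each index $i$ its own block of $\lfloor(1+8\varepsilon)b\rfloor$ colors. By Proposition 2.6, this block suffices for the light edges assigned to $i$. These edges avoid the vertices of $M_i$. So the same block can also color $\lfloor b\rfloor$ parallel edges of every pair in $M_i$.

A heavy pair $e$ gets $n_e\lfloor b\rfloor$ colored edges in this way. By Lemma 4.1 and $b\ge1/\varepsilon$, this number lies between $(1-O(\varepsilon))\mu_e$ and $\mu_e$. The uncolored edges thus have maximum degree $O(\varepsilon r)$, and Proposition 2.6 colors them with $O(\varepsilon r)$ new colors.

In total we use $r+O(\varepsilon r)=r+O(r^{1-c_0})$ colors and $\widetilde O(m)$ expected time. ∎

## 5 A Near-Linear Time Algorithm for "Near"-Goldberg–Seymour Coloring

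**Theorem 3.** *There are absolute constants $c,C>0$ and a randomized algorithm that colors any multigraph with at most $\max\{\lceil\Gamma\rceil,\ \Delta+C\Delta^{1-c}\}$ colors in $\widetilde O(m)$ expected time.*

We will apply Theorem 2 to an outer graph and color the pieces exactly. The pieces have few vertices but many edges, so we shrink them before using Proposition 2.7.

**Lemma 5.1.** *Let $P$ have at most $t+1$ vertices, and let $q$ be an integer with*
$$q\ge\max\{\Gamma(P),\ (1+1/t)\Delta(P),\ t+1\}.$$
*Then a $q$ edge coloring of $P$ can be found in $O(|E(P)|)+\mathrm{poly}(t,\log q)$ time.*

*Proof.* By Proposition 2.3, write the multiplicity vector of $P$ as $q\sum_i\lambda_iM_i$, where the sum is a convex combination of at most $(t+1)^2$ matchings. Use $M_i$ as the class of $a_i:=\lfloor(q-t-1)\lambda_i\rfloor$ colors.

This leaves $q':=q-\sum_ia_i=O(t^2)$ colors. The uncolored multigraph is $P'=\sum_i\lambda_i'M_i$, where
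$$\lambda'_i:=q\lambda_i-a_i\ge(t+1)\lambda_i\qquad\text{and}\qquad\sum_i\lambda_i'=q'.$$
Hence $\Gamma(P')\le q'$. Moreover, every vertex $v$ satisfies
$$q'-\deg_{P'}(v)=\sum_{i:\ M_i\text{ misses }v}\lambda'_i\ge(t+1)\Big(1-\frac{\deg_P(v)}q\Big)\ge1.$$
So Proposition 2.7 colors the $O(t^3)$ edges of $P'$ with $q'$ colors. ∎

*Proof of Theorem 3.* By Proposition 2.6, we may assume that $\Delta$ is large. Let $t:=\lfloor\Delta^{c_1}\rfloor$ for a small constant $c_1>0$, and let $\tau:=\Delta/t^5$.

**First step: splitting.** Let $H$ have multiplicities $\lfloor\mu_{uv}/\tau\rfloor$. It has at most $m/\tau$ edges and maximum degree at most $t^5$. Apply Theorem 1 to $H$ with $k=t^5+t^4$, obtaining sets $S_1,\dots,S_p$. Claim 3.3 with $d=t^5$ gives $|S_i|\le t$.

The multiplicities in $G$ are at least $\tau$ times those in $H$. So each $S_i$ is $(\Delta+\Delta/t)$-solid in $G$. Split $G$ along these sets. By Claim 3.3, the outer graph and the pieces have maximum degree at most $\Delta$, and $\Gamma(P_i)\le\max\{\Gamma(G),\Delta\}$. Each $S_i$ spans more than $\Delta$ edges, so $p\le m/\Delta$.

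**Second step: the outer graph.** We claim that $\Gamma(G_0)\le\Delta+2\Delta/t$. Let $U$ be an odd set of $G_0$ with $|U|\ge3$.

If $|U|>t$, the degree bound gives $2e(U)\le\Delta(1+1/t)(|U|-1)$. Otherwise $U$ stands for at most $t^2$ vertices of $G$, and rounding lost fewer than $\tau$ edges on each pair of them. The outer graph of $H$ has density at most $k$, so
$$2e(U)\le\tau k(|U|-1)+\tau t^4\le(\Delta+2\Delta/t)(|U|-1).$$
This proves the claim. Theorem 2 now colors $G_0$ with $\Delta+O(\Delta/t+\Delta^{1-c_0})$ colors.

**Third step: the pieces.** For each piece, find $q_i:=\lceil\max\{\Gamma(P_i),\Delta+\Delta/t\}\rceil$ by binary search with Proposition 2.3. Color the piece with $q_i$ colors by Lemma 5.1. Combining all the colorings by Observation 3.2 gives the claimed bound, with $c=\min\{c_0,c_1\}$.

The expected time is $\widetilde O(m)+(m/\Delta)\cdot\mathrm{poly}(t,\log m)$. This is $\widetilde O(m)$ when $c_1$ is small enough. ∎

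## 6 An Algorithm Within One Color of the Goldberg–Seymour Bound

**Theorem 4.** *A $\max\{\lceil\Gamma\rceil,\Delta+2\}$ edge coloring can be found in $m\cdot\mathrm{poly}(\Delta,\log m)$ expected time, plus the time to find perfect matchings in a collection of graphs. Each of these graphs has a perfect matching and $O(m)$ edges, and together they have $O(m\Delta\log m)$ edges.*

The algorithm of [OAI26] finds a maximum matching in $(n+m)^{1+o(1)}$ time with probability at least $2/3$. Repeating it until the matching is perfect gives Result 2.

### 6.1 Breaking Up a Large Piece

**Lemma 6.1.** *Let $\Delta(G)\le d$, and let $B$ be a set of vertices. Suppose $G[S]$ is connected and $|S|\ge8d^2(d|B|+2)$. In linear time, one can find a matching $Q$ in $G[S]$ that avoids $B$ and has at most $8d^2$ edges, such that every $U\subseteq S$ with $2e_{G-Q}(U)>d(|U|-1)$ has $|U|\le|S|/4$.*

*Proof.* Let $a:=\lfloor|S|/(4d^2)\rfloor$, so that $a\ge|S|/(8d^2)\ge d|B|+2$. Take a rooted spanning tree of $G[S]$, and repeatedly cut off a lowest subtree with at least $a$ vertices. This gives at most $8d^2$ connected *chunks*, each of size between $a$ and $da$, and fewer than $a$ leftover vertices.

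Every chunk has more than $d|B|$ tree edges, so one of them avoids $B$. Let $Q$ consist of one such edge per chunk. For $U$ as in the statement,
$$d>d|U|-2e_{G-Q}(U)\ge\delta_G(U)+2e_Q(U).$$
Each chunk that meets $U$ contributes to the right side: either it has a tree edge leaving $U$, or its edge of $Q$ lies inside $U$. So $U$ meets at most $d-1$ chunks. Hence $|U|\le(d-1)da+a\le|S|/4$. ∎

### 6.2 The Recursive Algorithm

Fix $h:=\Delta(\lceil\log_2n\rceil+2)$ and $T:=160\Delta^5h$, where $\Delta$ and $n$ refer to the original input.

The procedure $\mathtt{Peel}(G,d,B)$ receives a multigraph with $\Delta(G)\le d$ and $\Gamma(G)\le d+1$, and a set $B$ of *blocked* vertices. It returns a matching $F$ that avoids $B$, and a $(d+1)$ edge coloring of $G-F$.

> **Algorithm 3.** $\mathtt{Peel}(G,d,B)$. If $G$ has no edges, return at once.
> 1. Apply Theorem 1 with $k=d$, obtaining $S_1,\dots,S_p$. Let $B_0$ be the image of $B$ in $G_0$.
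> 2. Find a matching $M$ of $G_0$ covering all vertices of degree $d$, and give it color $d+1$. Call $\mathtt{Peel}(G_0-M,d-1,B_0)$, and let $F_0$ be the matching it returns.
> 3. For each $i$, let $P'_i:=P_i-F_0$.
>    - If $|S_i|\le T$, color $P_i'$ by Proposition 2.7 and let $F_i:=\emptyset$.
>    - Otherwise, let $B_i$ consist of $z_i$ and the vertices of $S_i$ that are in $B$ or covered by $F_0$. Apply Lemma 6.1 to $S_i$ and $B_i$ to get $Q_i$. Call $\mathtt{Peel}(P_i'-Q_i,\ d,\ B_i\cup V(Q_i))$, and let $F_i$ be the union of $Q_i$ and the matching it returns.
> 4. Let $F:=F_0\cup\dots\cup F_p$, and combine the colorings by Observation 3.2.

**Claim 6.2.** *Every recursive call satisfies the degree and density conditions, and the matching $M$ exists.*

*Proof.* By Theorem 1 and Claim 3.3, $G_0$ has maximum degree and density at most $d$. Apply Proposition 2.3 with $r=d$. Every matching with a positive coefficient covers all vertices of degree $d$, so $M$ exists. Then $G_0-M$ has maximum degree at most $d-1$ and density at most $d$.

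By Claim 3.3, each piece has maximum degree at most $d$ and density at most $d+1$. The same holds for its subgraphs. In particular, Proposition 2.7 uses at most $d+1$ colors on the small pieces. ∎

To find $M$, take two copies of $G_0$ and join the two copies of each vertex of degree below $d$. This graph has a perfect matching, and any perfect matching restricts to a suitable $M$.

**Claim 6.3.** *Starting from $d=\Delta$ and $B=\emptyset$, the recursion has depth at most $h$, and the size condition of Lemma 6.1 always holds.*

*Proof.* Consider a call on $P_i'-Q_i$. By Claim 3.3, none of its $d$-solid sets contains $z_i$. By Lemma 6.1, each of them has at most $|S_i|/4$ vertices. So a branch of the recursion has at most $\log_2n+1$ consecutive calls with an unchanged $d$. The depth is therefore at most $h$.

Since $F_0$ is a matching of $G_0$, it covers at most one vertex of each $S_i$. So each call enlarges the blocked set by at most $16\Delta^2+2\le18\Delta^2$ vertices. By induction along a branch, $|B_i|\le18\Delta^2h$, and thus $8d^2(d|B_i|+2)\le T$. ∎

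**Claim 6.4.** *The set $F$ is a matching that avoids $B$, and $G-F$ receives a $(d+1)$ edge coloring.*

*Proof.* We use induction on the recursion. The set $F_0$ is a matching of $G_0$ avoiding $B_0$, so it is a matching of $G$ avoiding $B$. Each $F_i$ is a matching that avoids $z_i$, so it lies inside $S_i$. It also avoids $B$ and the vertices covered by $F_0$. Hence $F$ is a matching avoiding $B$.

The outer graph and the pieces of $G-F$ are $G_0-F_0$ and the multigraphs $P'_i-F_i$. Each has been colored with $d+1$ colors, so Observation 3.2 applies. ∎

### 6.3 Concluding the Proof of Theorem 4

First apply Theorem 1 to the input with $k=\Delta+1$. By Claim 3.3, the resulting sets have at most $\Delta$ vertices each. Proposition 2.7 colors each piece with at most $\max\{\lceil\Gamma\rceil,\Delta+1\}$ colors in $\mathrm{poly}(\Delta)$ time.

The outer graph has maximum degree at most $\Delta$ and density at most $\Delta+1$. Run $\mathtt{Peel}$ on it with $d=\Delta$ and $B=\emptyset$, and give $F$ one more color. Observation 3.2 then yields the required coloring.

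For the runtime, note that a piece passed to a recursive call has at least $T$ internal edges and fewer than $\Delta$ boundary edges. So the total number of edges grows by a factor of at most $1+\Delta/T$ per level of the recursion. It is therefore $O(m)$ on each of the $h$ levels. Apart from finding $M$, a call spends $\mathrm{poly}(\Delta,\log m)$ expected time per edge, including the work on its small pieces. This proves Theorem 4. ∎
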